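\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Assum}[Thm]{Assumption}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\bEmb}{\overline{\mathrm{Emb}}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\ot}{\otimes}

\title[Odd-dimensional aspherical thickenings]{The rational homotopy groups of diffeomorphism groups of odd-dimensional aspherical thickenings and of spaces of long links of codimension 2}
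\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a compact parallelizable aspherical manifold, and let $M$ be its product with a disk, of odd dimension $n\ge\max(9,2\dim K+3)$. We determine the rational homotopy groups of the classifying space of framed $M$-bundles in all degrees $\ge2$. They are the sum of a $K$-theoretic term, an $L$-theoretic term, and the homology of a complex of graphs mapped to $K$. The last term is detected by configuration space integrals. As a consequence, we obtain the rational homotopy groups of the spaces of long links of codimension 2 in $\R^n$, with any number of components, for odd $n\ge9$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An embedding $\R^j\to\R^n$ is \emph{long} if it is the standard linear embedding outside a compact set. Let $\bEmb_c(\R^j,\R^n)$ be the space of long embeddings modulo immersions. We use the same notation for embeddings of $r$ parallel copies of $\R^j$, based at the trivial link. For $n-j\ge3$, Fresse, Turchin and Willwacher \cite{FTW17,FTW20} identified the rational homotopy groups of these spaces with hairy graph homology. Their proof uses the convergence of embedding calculus, which is not available in codimension 2.

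Two kinds of results are known in codimension 2. Lower bounds come from Kontsevich's configuration space integrals \cite{Kon94} and related invariants. They are due to Sakai--Watanabe \cite{SW12}, Budney--Gabai \cite{BG}, Watanabe \cite{Wat} and Yoshioka; see \cite{Iri26} for an account. Irikura \cite{Iri26} recently proved that $\pi_{(n-3)(\ell-1)}\bEmb_c(\R^{n-2},\R^n)\ot\Q$ is infinite-dimensional for odd $n\ge5$ and all $\ell\ge2$. Exact computations, by Fernandes and Mu\~noz-Ech\'aniz \cite{FM26}, reach degrees up to about $n$.

The complement of a trivial long link of codimension 2 is the product of a planar surface and a disk. The problem is therefore a case of a more general one: to compute the rational homotopy groups of $B\Diff_\partial(M)$ when $M$ is the product of an aspherical manifold and a disk. The method of Farrell and Hsiang \cite{FH78} answers this in degrees up to about $n/3$. For the odd-dimensional disk, Krannich and Randal-Williams \cite{KrRW} reached degrees up to about $3n/2$. Randal-Williams \cite{RW22} discusses the expectation that graph complexes account for the remaining classes of the disk.

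We solve the general problem in odd dimensions, with no upper bound on the degree.

\begin{Assum}
Throughout, $n=2m+1\ge9$, and $K$ is a compact connected parallelizable aspherical manifold of dimension $c<m$, possibly with boundary. We put $\pi=\pi_1K$ and $M=K\times D^{n-c}$.
\end{Assum}

Every group with a finite classifying space occurs when $n$ is large. Let $B\Diff^{\fr}_\partial(M)$ classify framed $M$-bundles that are trivialized along the boundary. Let $GC_n(K)$ be the graph complex of Definition~\ref{def:GC}. It is built from chains on the spaces $\Map(\Gamma,K)$, where $\Gamma$ is a connected graph with all valences at least 3. For $K$ a point it is Kontsevich's complex.

\begin{Thm}\label{thm:main}
For every $k\ge2$,
\[
\pi_kB\Diff^{\fr}_\partial(M)\ot\Q\;\cong\;H_k(GC_n(K))\oplus K_{k+1}(\Z\pi)^-_\Q\oplus L_{n+k+1}(\Z\pi)_\Q .
\]
The superscript denotes the $(-1)$-eigenspace of duality. Over $\R$, the projection to the first summand is given by configuration space integrals.
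\end{Thm}

\begin{Cor}\label{cor:unframed}
Suppose that the assembly maps for $K(\Z\pi)$ and $L(\Z\pi)$ are rational isomorphisms, as the Farrell--Jones conjecture predicts. Then for $k\ge2$,
\[
\pi_kB\Diff_\partial(M)\ot\Q\cong H_k(GC_n(K))\oplus\bigoplus_{i\ge1}H_{k-4i}(\pi;\Q)\oplus\bigoplus_{i>m}H_{n+k+1-4i}(\pi;\Q).
\]
\end{Cor}

\begin{Cor}\label{cor:links}
Let $K_r$ be a $2$-disk with $r$ holes. For $k\ge2$,
\[
\pi_k\bEmb_c\bigl(\textstyle\bigsqcup_r\R^{n-2},\R^n\bigr)\ot\Q\;\cong\;H_k\bigl(GC_n(K_r)/GC_n(*)\bigr)\oplus\Q^{ra_k}\oplus\Q^{rb_k}.
\]
Here $a_k=1$ if $k\equiv1\pmod4$, $b_k=1$ if $k+n\equiv0\pmod4$, and each is $0$ otherwise.
\end{Cor}

For the proof we attach infinitely many handles to $M$ and let part of the boundary move. The moduli space of these handlebodies fibers over that of their boundaries, and the fiber contains $B\Diff^{\fr}_\partial(M)$ as a retract. This fibration is used in \cite{Kra22,KrRW}, and the homology of its total space and base is known by \cite{BP17,Fer25,GRW17}. We construct a fiberwise graph model by integrating over handlebodies with a cylindrical end. In the twisted cohomology of this model all graphs with an edge cancel, and what is left is the twisted cohomology of the total space. This forces the model to be correct on the fiber.

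Several ingredients are borrowed. The passage to twisted coefficients is from \cite{RW18}, and the use of embedding calculus to control group actions is from \cite{KuRW20}. Lemma~\ref{lem:devissage} is a simple relative of a theorem of Djament and Vespa \cite{DV19}. Equivariant propagators appear in \cite{Les11,Wat}, cylindrical ends in \cite{CILW}, and localization by nested collars in \cite{KT99}. A cancellation between two kinds of edges is used in even dimensions in \cite{FNW}.

\begin{Rem}\label{rem:compare}
For $K$ a point, Corollary~\ref{cor:unframed} agrees with \cite[Theorem A]{KrRW} in the range of that theorem.

For $r=1$, Corollary~\ref{cor:links} contains Irikura's theorem for $n\ge9$. Indeed, the graph complex splits according to the image $d\Z$ of $\pi_1\Gamma\to\Z$. For each $d$, the $\ell$-loop homology in degree $(n-3)(\ell-1)$ surjects onto the space of trivalent graphs modulo IHX, which the $\mathfrak{sl}_2$ weight system shows to be nonzero.

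Our formula has no infinite-dimensional group in degrees $2\le k<n-3$. The introduction of \cite{Iri26} attributes to \cite{FM26} such a group one degree below the 2-loop classes when $n$ is odd. Read literally, this differs from our result, and we have not located the origin of the difference. We do not treat $k\le1$ or $n=5,7$.
\end{Rem}

Section~\ref{sec:prelim} introduces the graph complex, the handlebodies and a class of modules. Section~\ref{sec:twisted} computes the twisted homology of the moduli spaces. Section~\ref{sec:integral} constructs the integral, and Section~\ref{sec:proof} proves the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notations}

Put $R=\Z\pi$ and $\Lambda=\R\pi$. From now on, homology and tensor products are over $\R$; this does not affect dimensions. For a nonempty finite set $A$, let $\Lambda(A)$ be the coinvariants of the diagonal action of $\pi$ on $\Lambda^{\ot A}$. Since this action is free, $H_*(K;\Lambda^{\ot A})$ is $\Lambda(A)$, concentrated in degree 0.

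Classifying spaces are Kan complexes whose simplices are smooth bundles over $\Delta^p$, and a differential form is a compatible family of smooth forms. Let $U$ be a local system and $U^\vee$ its full dual. A $U$-valued form takes values locally in a finite-dimensional subspace. A $U^\vee$-valued form is locally a linear map from $U$ to real forms. The two kinds can be paired, and $\Omega^*(Y;U^\vee)$ has cohomology $H_*(Y;U)^\vee$.

\subsection{Graph complexes}

A \emph{graph} is finite and may have loops, multiple edges and \emph{hairs}, that is, free half-edges. Every vertex has valence at least 3, hairs included. A graph with $v$ vertices, $e$ edges and $h$ hairs has degree
\begin{equation}\label{eq:degree}
|\Gamma|=2me+mh-nv\ \ge\ (m-1)v .
\end{equation}
We order the vertices and the hairs and direct the edges. Transposing two vertices or reversing an edge gives the sign $-1$, and transposing two hairs gives $(-1)^m$.

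An edge $\varepsilon$ from $u$ to $u'$ defines a local system $\Lambda_\varepsilon$ on $K^v$. Its fiber is spanned by the homotopy classes of paths from the $u$-th point to the $u'$-th point.

\begin{Def}\label{def:GC}
The complex $GC_n(K)$ is the sum of the complexes $C_{*-|\Gamma|}(K^v;\bigotimes_\varepsilon\Lambda_\varepsilon)$ over connected graphs without hairs, modulo isomorphisms with the above signs. Its differential is the singular boundary plus the sum of all vertex splittings. A splitting acts by a diagonal map $K^v\to K^{v+1}$ and labels the new edge by the constant path.
\end{Def}

The summand of $\Gamma$ computes the homology of $\Map(\Gamma,K)$. In the introduction this complex is taken over $\Q$.

\subsection{Handlebodies}

Let $W_0$ be the interior of $K\times D^{2m-c}$. Let $V$ be the boundary connected sum of $W_0\times(-\infty,0]$ with copies of $S^m\times D^{m+1}$ at a sequence of points tending to infinity. We embed these handles in $W_0\times\R$ in the standard way, which gives $V$ a framing. Put $W=\partial V$.

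Let $B_V$ classify framed $V$-bundles, and let $B_W$ classify $W$-bundles with a framing of $TW\oplus\R$. Over each simplex, the bundle and its framing are standard outside a compact set. We always take base components. The total spaces have a map $f$ to $K$ which is standard outside a compact set, and it is unique up to contractible choice.

Let $\cF$ be the fiber of $B_V\to B_W$, and put $\cF_0=B\Diff^{\fr}_\partial(M)$. The inclusions $M\subset V\subset W_0\times\R$ make $\cF_0$ a retract of $\cF$.

Using universal covers, put
\[
H=H_m(\widetilde W),\qquad L=H_m(\widetilde V),\qquad X=\ker(H\to L).
\]
These are free $\Lambda$-modules. The intersection form $\langle\,,\rangle\colon H\ot H\to\Lambda$ has a hyperbolic basis $e_i,f_i$ with $e_i\in X$, and it pairs $L$ with $X$. The framing refines it to a quadratic form on $\pi_mW$.

Let $G$ be the stable unitary group of this quadratic form over $R$, and let $P\subset G$ be the stabilizer of $X$. Then $P=GL\ltimes N$, where $GL=GL_\infty(R)$ and $N\ot\R$ is the $(-1)^{m+1}$-hermitian part of $X\ot_\Lambda X$. The extension $X\to H\to L$ defines a class
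\[
b\in H^1(P;\mathrm{Hom}(L\ot L,\Lambda)).
\]
Monodromy gives a commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}B_V&\longrightarrow&B_W\\ \downarrow&&\downarrow\\ BP&\longrightarrow&BG .\end{array}
\end{equation}

\begin{Lem}\label{lem:onto}
The images of $\pi_1B_V$ and $\pi_1B_W$ contain $[P,P]$ and $[G,G]$, respectively.
\end{Lem}

\begin{proof}
The group $[P,P]$ is generated by the off-diagonal elementary elements of $GL$ and of $N$ with an entry $\gamma\in\pi$. The group $[G,G]$ is generated by these and their analogues for the complementary Lagrangian \cite{Bak81}. Dragging a handle along a loop gives a loop in $B_V$, and conjugation by it reduces us to $\gamma=1$.

By a theorem of Wall, these elements are induced by diffeomorphisms of a simply connected handlebody; see \cite[Section 3]{Kra22}. We restore the framing by twisting the handles by elements of $\pi_mSO(m)$, which act trivially on $H$. This is possible because $\pi_mSO(m)\to\pi_mSO(n)$ is onto for $m\ne7$, while for $m=7$ its cokernel $\Z/2$ is detected by the quadratic form. For $G$, apply the same argument also to the complementary handlebody.
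\end{proof}

Each space $Y$ in \eqref{eq:square} is a component of the stabilization of a homotopy commutative monoid, under stacking or direct sum. Hence its plus construction $Y^+$ is an H-space \cite{RW13}. Let $Y^a$ be the homotopy fiber of $Y\to Y^+$. The group $\pi_1Y^a$ is a perfect central extension of the commutator subgroup of $\pi_1Y$. A proper subgroup of a perfect group cannot surject onto a quotient by a central subgroup. So Lemma~\ref{lem:onto} shows that $B_V^a\to BP^a$ and $B_W^a\to BG^a$ are onto on $\pi_1$.

\begin{Def}
Let $T$ be the fiber of $B_W^a\to BG^a$. Let $B$ be the covering of $B_W^a\times^h_{BG^a}BP^a$ that corresponds to the image of $\pi_1B_V^a$. Let $\cF^a$ be the fiber of $B_V^a\to B$.
\end{Def}

The spaces $T$ and $\cF^a$ are connected. Taking total fibers of squares gives, up to components, a fiber sequence
\begin{equation}\label{eq:fib}
\cF^a\longrightarrow\cF\longrightarrow\cF',
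\end{equation}
where $\cF'$ is the total fiber of the plus construction of \eqref{eq:square}.

\subsection{Tame modules}

Let $J$ be $H$ or $L$. Consider a group $\Pi$ that acts on $J$ through a surjection onto $[G,G]$ or $[GL,GL]$, respectively.

\begin{Def}
A $\Pi$-module is \emph{$J$-tame of degree $\le d$} if it has a finite filtration in which each quotient is a subquotient of a sum of copies of $J^{\ot i}$, for some $i\le d$. It is \emph{positive} if each such $i$ can be taken to be at least 1.
\end{Def}

Tame modules are closed under subquotients, extensions and tensor products.

\begin{Lem}\label{lem:devissage}
\begin{enumerate}
\item Let $\mathcal C$ be a class of $\Pi$-modules that contains all $H^{\ot d}$. Suppose that it is closed under direct sums, has the two-out-of-three property for short exact sequences, and contains each module with a left resolution in $\mathcal C$. Then $\mathcal C$ contains all $H$-tame modules.
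\item If $Y\ne0$ is $H$-tame, then $(Y\ot H^{\ot d})_\Pi\ne0$ for some $d$.
\item If $Y\ne0$ is $L$-tame, then $(Y\ot X^{\ot d})_\Pi\ne0$ for some $d$. If $Y$ is moreover positive, then $Y^\Pi=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
A \emph{monomial} is a tensor product of vectors $e_i\gamma$ and $f_i\gamma$ with $\gamma\in\pi$. Let $F^d_j\subset H^{\ot d}$ be the submodule generated by the monomials whose basis vectors are distinct and include at most $j$ dual pairs. We first show that $H^{\ot d}/F^d_0$ is tame of degree $<d$.

We have $F^d_d=H^{\ot d}$. Indeed, suppose that a basis vector is repeated in a monomial. Replace one occurrence by a new vector $e_i$, and apply the logarithm of the elementary transvection that adds the old vector to $e_i$. The result is the given monomial plus monomials with more distinct basis vectors, so induction applies.

Next, fix $j$ pairs of slots and elements of $\pi$ for these slots. Given $w\in F_0^{d-2j}$, insert dual pairs $e_i\gamma\ot f_i\gamma'$ with large distinct indices $i$. The tensor $(e_i+e_{i'})\gamma\ot(f_i-f_{i'})\gamma'$ is, up to sign, a translate of $e_i\gamma\ot f_{i'}\gamma'$. Hence the class of the result in $F^d_j/F^d_{j-1}$ does not depend on the indices. We obtain equivariant maps $F_0^{d-2j}\to F^d_j/F^d_{j-1}$ whose images span the target. This proves the claim.

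Put $\Sigma=\R[\pi\wr\mathfrak S_d]$, so that $H^{\ot d}$ is a projective right $\Sigma$-module. Let $Y\subset H^{\ot d}\ot_\Sigma E_0$ be a submodule, with $E_0$ free, and put
\[
E(Y)=\{\epsilon\in E_0: e_1\ot\dots\ot e_d\ot\epsilon\in Y\}.
\]
This is a $\Sigma$-submodule. Pairing the $d$ slots of $u\in Y$ with $h_1,\dots,h_d\in H$ in all orders gives an element $u(h)\in E_0$, and this pairing is $\Pi$-invariant.

Take the $h_i$ to be basis vectors, and take $g$ so large that $u$ and the $h_i$ involve only indices $\le g$. Let $\sigma_i$ be the elementary transvection that acts on these indices by $w\mapsto w+e_{g+i}\langle h_i,w\rangle$. Then
\[
(\sigma_1-1)\cdots(\sigma_d-1)u=e_{g+1}\ot\dots\ot e_{g+d}\ot u(h).
\]
So all coefficients $u(h)$ lie in $E(Y)$, that is, $Y\subset H^{\ot d}\ot_\Sigma E(Y)$. On the other hand, $Y$ contains the image of $F^d_0\ot E(Y)$. Thus $(H^{\ot d}\ot_\Sigma E(Y))/Y$ is tame of degree $<d$. A free resolution of $E(Y)$ shows that $H^{\ot d}\ot_\Sigma E(Y)\in\mathcal C$, and (1) follows by induction on $d$.

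For (2) we may pass to a nonzero quotient of the form $Y_1/Y_2$, with $Y_1,Y_2$ as above. If $E(Y_1)\ne E(Y_2)$, then $u(h)$ gives a nonzero invariant pairing with values in $E(Y_1)/E(Y_2)$. Otherwise $Y_1/Y_2$ has degree $<d$, and we use induction.

For $L$ there are no dual pairs, so the same argument shows that each subquotient has the form $L^{\ot d}\ot_\Sigma E$. This gives (3).
\end{proof}

\section{Twisted homology of the moduli spaces}\label{sec:twisted}

In \S\ref{ss:stable} we compute the twisted homology of the four spaces $Y^a$. In \S\ref{ss:tame} we show that $T$ and $\cF^a$ have tame homology. In \S\ref{ss:B} we deduce the twisted homology of $B$.

\subsection{Stable homology}\label{ss:stable}

We use two known theorems. For the first, let $Y\to K$ be a fibration with a section and with $(m+1)$-connected fiber. Let $B_W^Y$ and $B_V^Y$ classify bundles as before, together with a lift of $f$ to $Y$ that equals the section outside a compact set.

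\begin{Thm}[\cite{GRW17,Fer25}]\label{thm:GRW}
The Pontryagin--Thom maps
\[
B_W^Y\to\Omega_0^{\infty+2m}\Sigma^\infty(S^{2m}\times Y)_+,\qquad B_V^Y\to\Omega_0^\infty\Sigma^\infty Y_+
\]
are homology isomorphisms. Restriction to the boundary corresponds to a map of spectra that acts on homology by the cross product with $[S^{2m}]$.
\end{Thm}

These are the versions with tangential structures of the theorems of Galatius--Randal-Williams and of Fernandes. They apply since the structure maps and the pair $(V,W)$ are $m$-connected. For $K$ a point, the second is \cite[Theorem A*]{BP17}. The sphere $S^{2m}$ records the direction of the summand $\R$, and its generator pulls back to half the Euler class $e$.

For the second theorem, let $\mathbf P$ be the category of finitely generated free $R$-modules, and let $\mathrm q(E)$ be the group of $(-1)^m$-quadratic forms on $E$.

\begin{Thm}[Djament and Scorichenko; see \cite{Dja12}]\label{thm:Dja}
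Let $F$ and $F'$ be a covariant and a contravariant polynomial functor from $\mathbf P$ to real vector spaces. With stabilized coefficients, there are natural isomorphisms
\begin{align*}
H_*(G;F)&\cong H_*(G)\ot\Tor^{\mathbf P}_*(\R[\mathrm q],F),\\
H_*(GL;F'\ot F)&\cong H_*(GL)\ot\Tor^{\mathbf P}_*(F',F).
\end{align*}
The components in $\Tor_0$ are induced by the projections onto coinvariants.
\end{Thm}

We have $H^j_c(W;\Lambda)=0$ for $j<m$ and $H^m_c(W;\Lambda)=H$. So this identification comes from a unique class on the total space over $B_W$, which we write as $h\mapsto\langle h,z\rangle$. For a nonempty finite set $A$, fiber integration gives classes
\[
\kappa_A=\int_W\prod_{a\in A}\langle h_a,z\rangle,\qquad
\kappa^e_A=\int_We\prod_{a\in A}\langle h_a,z\rangle
\]
of degrees $m|A|-2m$ and $m|A|$, with coefficients in $\mathrm{Hom}(H^{\ot A},\Lambda(A))$. For $|A|=2$, the class $\kappa_A$ is the intersection form up to sign.

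A \emph{marked partition} of a finite set is a partition into \emph{plain blocks}, of size at least 2, and \emph{$e$-blocks}, of any size. Its \emph{value} is $\bigotimes_A\Lambda(A)$, placed in the degree of the corresponding product of classes $\kappa_A$ and $\kappa^e_A$. A matching $\mu$ has value $\Lambda^{\ot\mu}$, with one factor for each pair.

\begin{Prop}\label{prop:stable}
Evaluation of products of the classes $\kappa_A$, $\kappa_A^e$, $\langle\,,\rangle$ and $b$ gives the following isomorphisms.
\begin{enumerate}
\item $H_*(B_W^a;H^{\ot Q})$ is the sum of the values of all marked partitions of $Q$.
\item $H_*(B_V^a;X^{\ot Q})$ is the sum of the values of those with only $e$-blocks.
\item $H_*(BG^a;H^{\ot Q})$ is the sum of the values of all perfect matchings of $Q$, in degree $0$.
\item $H_*(BP^a;H^{\ot O}\ot L^{\ot S}\ot X^{\ot Q})$ is the sum of the values of the perfect matchings of $O\sqcup S\sqcup Q$ with no pair of type $OS$ or $QQ$. The degree is the number of pairs of type $SS$.
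\end{enumerate}
\end{Prop}

\begin{proof}
In each case, the classes define a derived map from the local system $U$ on $Y$ to a constant graded vector space $Z$. We claim that it suffices to show that $H_*(Y;U)\to H_*(Y)\ot Z$ is an isomorphism.

The group $\pi_1Y^+$ acts trivially on $H_*(Y^a;U)$. Indeed, a class comes from finitely many handles or basis vectors, a loop in $Y^+$ can be represented on other ones, and the sum operation is compatible with the H-space structure. So $\pi_1Y^+$ acts nilpotently on the homology of $Y^a$ with coefficients in the cone of $U\to Z$. The lowest nonzero such group would give a nonzero homology group of $Y$ with these coefficients. This proves the claim.

(1), (2). Apply Theorem~\ref{thm:GRW} to the bundle over $K$ with fiber $K(R^Q,m+2)$, on which $\pi$ acts by multiplication. The fibers of $B_W^Y\to B_W$ and $B_V^Y\to B_V$ are $K(H^m_c(W;R)^Q,2)$ and $K(H^m_c(V;R)^Q,2)$. Scaling the $Q$ coordinates splits all homology groups into weights. In weight $(1,\dots,1)$, the homology of these fibers is $H^{\ot Q}$ and $X^{\ot Q}$, respectively, in degree $2|Q|$. So the homology of the total spaces in this weight is the required twisted homology.

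On the other side we have the symmetric coalgebra on the positive-degree homology of the spectrum. The generators of weight zero give $H_*(B_W)$ or $H_*(B_V)$. In the weight of a subset $A\ne\emptyset$, the homology of the bundle over $K$ is $\Lambda(A)$ in degree $(m+2)|A|$. For $W$ it contributes two copies of $\Lambda(A)$, detected by $\kappa_A$ and $\kappa_A^e$, and the first has positive degree exactly when $|A|\ge2$. For $V$ it contributes only the second.

(3). By the sum--diagonal adjunction, $\Tor^{\mathbf P}_*(F',(-)^{\ot d})$ is the derived linearization of $F'(E_1\oplus\dots\oplus E_d)$ in each variable. For a reduced functor $A$ to abelian groups, $\R[A]$ and $A\ot\R$ have the same derived linearization, since a highly connected space has the same real homology and homotopy in the stable range. The functor $\mathrm q\ot\R$ is a summand of the diagonal of a biadditive functor, so its linearization vanishes. Hence the linearization of $\R[\mathrm q(E_1\oplus\dots\oplus E_d)]$ in $E_1$ is
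\[
\R[\mathrm q(E_2\oplus\dots\oplus E_d)]\ot\bigoplus_{j>1}\mathrm{Sesq}(E_1,E_j)_\R .
\]
Continuing with $E_j$, and so on, gives the perfect matchings in degree 0. Now use Theorem~\ref{thm:Dja}.

(4). In the same way, $H_*(GL;L^{\ot S}\ot X^{\ot Q})$ is $H_*(GL)$ tensored with the values of the bijections $S\to Q$. Suppose first that $O=\emptyset$. Then $N$ acts trivially on the coefficients, and the Hochschild--Serre spectral sequence has
\[
E^2_{*,q}=H_*\bigl(GL;{\textstyle\bigwedge}^q(N\ot\R)\ot L^{\ot S}\ot X^{\ot Q}\bigr).
\]
Passing from $X\ot X$ to $X\ot_\Lambda X$ means taking coinvariants of $\pi$. These actions are free on the coefficients and on their homology. So only the row $2q=|S|-|Q|$ is nonzero, and in it each factor $N$ joins two elements of $S$. This is the assertion for $O=\emptyset$.

In general, $H$ is the fiber of $b\colon L\to X[1]$. Filtering accordingly, we see that evaluation identifies the homology with $H_*(P)$ tensored with the homology of a complex of matchings. This complex is a sum, over the perfect matchings, of tensor products of one complex for each pair. For type $OO$ the complex is $\Lambda\to\Lambda^2$, whose homology $\Lambda$ is detected by $\langle\,,\rangle$. For type $OS$ it is an isomorphism $\Lambda\to\Lambda$. For type $QQ$ it is zero, and for the other types it is $\Lambda$.
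\end{proof}

\subsection{Tameness of the fibers}\label{ss:tame}

\begin{Prop}\label{prop:tame}
The $\pi_1B_W^a$-modules $H_q(T)$ are $H$-tame, and the $\pi_1B_V^a$-modules $H_q(\cF^a)$ are $L$-tame. For $k\ge2$, the module $(\pi_k\cF/\pi_k\cF_0)\ot\R$ is $L$-tame and positive.
\end{Prop}

\begin{proof}
Let $(\cN,J)$ be $(W,H)$ or $(V,L)$. Call a group with an action \emph{tame} if it has a finite invariant series with abelian quotients that are tame after tensoring with $\R$. We first prove that the homotopy groups of $T$ and $\cF^a$ are tame.

We work with compact manifolds $\cN_g$ with $g$ handles. All the exact sequences below are natural in $g$, and their number does not depend on $g$, so we may pass to the colimit. The actions are induced by conjugation by diffeomorphisms.

\emph{Higher homotopy groups of $\Diff_\partial(\cN_g)$.} Write $\cN_g=\cN_0\cup\cN^\circ$, where $\cN_0$ is a collar of a fixed face on which the conjugating diffeomorphisms are the identity. Let $\partial_0$ be the rest of the boundary. There is an equivariant fiber sequence
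\[
\Diff_\partial(\cN_0)\to\Diff_\partial(\cN_g)\to\Emb_{\partial_0}(\cN^\circ,\cN_g),
\]
and the action on the first term is trivial. The manifold $\cN^\circ$ is obtained from $\partial_0$ by attaching handles of the single index $h=\dim\cN-m$, and $H^h(\cN^\circ,\partial_0;\Lambda)=J$. Since $m\ge3$, the Goodwillie--Weiss tower of the last term converges, at a rate independent of $g$ \cite{GW99,GK15}.

The first layer has homotopy groups $H^h(\cN^\circ,\partial_0;\pi_{h+k}\mathrm{Fr}(\cN_g))$, where $\mathrm{Fr}$ is the frame bundle. For $r\ge2$, the $r$-th layer is a space of sections. Its homotopy groups, tensored with $\R$, have finite filtrations by subquotients of groups
\[
H^p\bigl((\cN^\circ)^r,\ \text{diagonals}\cup\partial_0;\ U\bigr).
\]
Here $U$ is a real homotopy group of the total fiber of the cube of configuration spaces of $\cN_g$.

By the Fadell--Neuwirth fibrations, $U$ is built from higher homotopy groups of $\cN_g$ with some points removed. The universal cover of that manifold is a wedge of spheres. Its real homotopy groups are therefore built from tensor powers of its reduced homology, which consists of $J$ and a trivial module. So $U$ is tame. By Mayer--Vietoris for the diagonals, the displayed group is built from the modules $J^{\ot i}\ot_{\pi^i}U$ with $1\le i\le r$. Thus all layers contribute positive tame modules.

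\emph{Mapping classes that act trivially on $J$.} We compare with block diffeomorphisms and with homotopy equivalences, relative to the boundary. The kernel of the first comparison comes from concordances. These can be moved into $\cN_0$ by Morlet's disjunction lemma \cite{BLR75}, so this kernel is central and has trivial action.

The kernel of the second comparison is a quotient of the structure group of $\cN_g\times I$. By the surgery sequence, it is built from an $L$-group, which is realized in $\cN_0$, and from normal invariants. Over $\R$, the latter are sums of groups $H^j(\cN_g,\partial)$.

Finally, obstruction theory filters the group of homotopy equivalences acting trivially on $J$ by subquotients of the groups $H^j(\cN_g,\partial;\pi_j\cN_g)$. All these groups are tame by Poincar\'e duality, because $\cN_g\simeq K\vee\bigvee S^m$.

\emph{Framings and plus constructions.} Framings contribute subquotients of the groups $H^j(\cN_g,\partial;\pi_{j+k}SO(n))$. These are tame, and positive modulo the contribution of $\cN_0$. This completes the proof of the last assertion. The passage to $T$ and $\cF^a$ adds homotopy groups of fibers of maps of plus constructions, on which $\pi_1B_W^a$ and $\pi_1B_V^a$ act trivially.

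So the homotopy groups of $T$ and $\cF^a$ are tame. Refine their Postnikov towers according to the invariant series. The fundamental groups of $T$ and $\cF^a$ act trivially on $J$, hence on the successive quotients of any tame module. Each Serre spectral sequence in the tower therefore has an $E^2$-term built from tensor products of tame modules. This proves the proposition.
\end{proof}

\begin{Lem}\label{lem:H1}
Let $F$ be $T$ or $\cF^a$, and suppose that $H_1(F)=0$. Then $\pi_1F$ is locally finite, and every connected covering of $F$ induces an isomorphism on real homology.
\end{Lem}

\begin{proof}
Suppose that the series for $\pi_1F$ has a quotient $A$ with $A\ot\R\ne0$, and take the topmost one. The quotient group above $A$ is solvable and torsion, hence locally finite. It acts unipotently, hence trivially, on $A\ot\R$. Then $H_1(F)$ surjects onto $A\ot\R$, a contradiction. So $\pi_1F$ is locally finite. The homology of the universal cover is tame by the preceding proof, so $\pi_1F$ acts on it unipotently, hence trivially.
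\end{proof}

\subsection{The twisted homology of $B$}\label{ss:B}

\begin{Prop}\label{prop:B}
\begin{enumerate}
\item Cap products with $b$ and $\langle\,,\rangle$ give an isomorphism
\[
H_*(B;L^{\ot S}\ot X^{\ot Q})\cong\bigoplus_\mu\Lambda^{\ot\mu}\ot H_*(B;X^{\ot Q_\mu}).
\]
Here $\mu$ runs over the matchings in $S\sqcup Q$ that cover $S$ and have no pair of type $QQ$, and $Q_\mu$ is the unmatched set. Pairs of type $SS$ have degree $1$.
\item The classes $\kappa_A$ and $\kappa_A^e$ identify $H_*(B;X^{\ot Q})$ with the sum of the values of the marked partitions whose plain blocks have size at least $3$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Proposition~\ref{prop:stable}, $H_1(B_W^a;H^{\ot d})=0$ and $H_2(BG^a;H^{\ot d})=0$. So $H_1(T)\ot H^{\ot d}$ has zero coinvariants for every $d$, and $H_1(T)=0$ by Lemma~\ref{lem:devissage}(2). The fiber of $B\to BP^a$ is a connected covering of $T$. By Lemma~\ref{lem:H1}, the left side of (1) is thus $H_*(BP^a;C_*(T)\ot L^{\ot S}\ot X^{\ot Q})$.

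Let $H^{\langle Q\rangle}$ be the complex $\bigoplus_\nu\Lambda^{\ot\nu}\ot H^{\ot Q_\nu}$. Here $\nu$ runs over the matchings in $Q$, each pair has degree $-1$, and the differential contracts one more pair of slots. Since $X$ is isotropic, there is a chain map $X^{\ot Q}\to H^{\langle Q\rangle}$. For every nonnegatively graded local system of complexes $Y$ on $BG^a$, cap products and this chain map give a natural map
\[
\Theta_Y\colon C_*(BP^a;Y\ot L^{\ot S}\ot X^{\ot Q})\to\bigoplus_\mu\Lambda^{\ot\mu}\ot C_*(BG^a;Y\ot H^{\langle Q_\mu\rangle}).
\]

In parts (1) and (3) of Proposition~\ref{prop:stable}, replacing a factor $H^{\ot Q}$ by $H^{\langle Q\rangle}$ removes exactly the summands with a plain pair inside $Q$. Indeed, each such pair may or may not belong to $\nu$, and the differential maps one choice isomorphically to the other. Comparison with part (4) shows that $\Theta_Y$ is a quasi-isomorphism for $Y=H^{\ot O}$.

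By Lemma~\ref{lem:devissage}(1), the same holds for every tame module. By Proposition~\ref{prop:tame}, it then holds for $Y=C_*(T)$. For this $Y$ the target is $\bigoplus_\mu\Lambda^{\ot\mu}\ot C_*(B_W^a;H^{\langle Q_\mu\rangle})$. The case $S=\emptyset$ gives (2), and the general case then gives (1).
\end{proof}

\section{Construction of the configuration space integral}\label{sec:integral}

In this section we work over $B_0=B_W\times^h_{BG}BP$, to which both $B_V$ and $B$ map. We construct propagators in \S\ref{ss:prop} and the graph model in \S\ref{ss:model}.

\subsection{Propagators}\label{ss:prop}

Put $\widehat V=V\cup(W\times[0,\infty))$, with translation-invariant framing on the cylinder. Choose a collapse map $\widehat V\to W_0\times\R$ which is a product on the cylinder. We take it to be the identity outside small disjoint neighborhoods $N_i$ of the handles and the half-cylinders over them.

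Let $t$ be the last coordinate. Let $\rho_0\ge0$ be a collar coordinate for the end of $W_0$, and put $\rho=\max(\rho_0,-t-1)$. We pull these functions back to $\widehat V$, and we assume that $\rho$ varies by less than 1 on each $N_i$. In families, we choose $t$ to be at most 0 on $V$, the usual coordinate on the cylinder, and standard outside a compact set. We extend $\rho$ by 0 over that compact set and the half-cylinder on its boundary part. The map $f$ is translation-invariant on the cylinder. On $W\times\R$ we use $\rho=\rho_0$.

We use the following consequence of the de Rham theorem and the Serre spectral sequence. Suppose that a $k$-form is prescribed on a closed subbundle of a bundle over a connected base, and that its exterior derivative is prescribed everywhere, compatibly. Suppose that the relative cohomology of the fiber vanishes in degrees $\le k$. Then the form extends as soon as it extends over one fiber. If the cohomology vanishes only in degrees $<k$, it suffices to have a monodromy-invariant class of fiberwise extensions.

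By the second statement, $z$ is represented by a closed $H$-valued $m$-form that is standard outside a compact set. The standard form is a sum of forms supported on the handles. Choose over $B_0$ a smooth Lagrangian complement to $X$, standard on almost all handles over each simplex. Then $z=x+y$, where $x$ is $L$-valued and closed, $y$ is $X$-valued, and $dy=-bx$. Here $b$ is a closed 1-form on $B_0$ that represents the class $b$.

Since $H^j_c(V,W;L)=0$ for $j\le m$, the form $x$ extends over $B_V$ to a closed form on $\widehat V$ that is translation-invariant on the cylinder and standard outside a compact set. For a pair of points $(p,q)$ put
\[
s=t(q)-t(p),\qquad\lambda=\langle x(p),y(q)\rangle,\qquad\beta=d\lambda=\pm\langle x(p),b\,x(q)\rangle .
\]
Let $\tau$ exchange $p$ and $q$. Then $\lambda+\tau^*\lambda=\langle z(p),z(q)\rangle$ and $\tau^*\beta=-\beta$. We fix the sign of the pairing so that $\langle z(p),z(q)\rangle$ computes intersection numbers of $m$-cycles.

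Let $\omega$ be the round unit volume form on $S^{2m}$. A \emph{propagator} on a framed $n$-manifold $\cN$ with fundamental group $\pi$ is a $2m$-form on the blow-up of $\widetilde\cN\times_\pi\widetilde\cN$ along the diagonal. We require that it restrict to $\omega$ on the boundary, that $\tau$ change its sign, and that its support be proper over $\cN\times\cN$. We regard it as a $\Lambda$-valued form on the compactified two-point configuration space of $\cN$.

\begin{Prop}\label{prop:prop}
There are propagators $\eta_\infty$ on $W\times\R$ over $B_0$, and $\eta$ on $\widehat V$ over $B_V$, with exterior derivative $\beta$ and with the following properties.
\begin{enumerate}
\item The form $\eta_\infty$ is pulled back from the quotient by simultaneous translation, and $\eta_\infty=\lambda$ where $s\ge1$.
\item On the set $\max(t(p),t(q))\ge2$, we have $\eta=\eta_\infty$ where $t(p),t(q)>0$, and $\eta=\lambda$ where $s\ge1$.
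\item For each simplex there is a number $a$ such that both forms are independent of the base where $\rho(p),\rho(q)>a$, and are pulled back along $(f(p),t(p),q)$ where $\rho(q)>\max(a,\rho(p)+1)$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{No handles.} Let $\vartheta$ be a symmetric Thom form of the diagonal of $W_0$, with small support. Since $W_0\simeq K$ and $2c<2m$, there is a symmetric $\Lambda$-valued form $\alpha$ with $d\alpha=-\vartheta$. On the set $\{\rho(q)\ge\rho(p)+\frac12\}$ this form is closed, and $(p,q)\mapsto(f(p),q)$ is a homotopy equivalence from that set to $K\times\{\rho\ge\frac12\}$. After subtracting a symmetric exact form, we may therefore assume that $\alpha$ is pulled back along this map where $\rho(q)\ge\rho(p)+1$.

Choose a closed propagator $\eta'$ on $W_0\times\R$ that is pulled back from the quotient by translation, is supported near the diagonal of $W_0$, and equals $\pm\vartheta/2$ where $\pm s\ge1$. To obtain it, place half a Thom form at each pole of the sphere bundle of $TW_0\oplus\R$. The resulting form is anti-invariant with fiber integral 1, so it differs from $\omega$ by an exact form, which we subtract near the boundary.

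Let $\chi$ be an odd function that vanishes near 0 and equals $\frac12$ on $[1,\infty)$. Then $\eta_0=\eta'+d(\chi(s)\alpha)$ vanishes for $|s|\ge1$ and satisfies (3) with $a=0$.

\emph{The standard fiber.} In the remaining steps we extend anti-invariant forms. Since $\tau$ fixes the diagonal pointwise, the boundary of the blow-up does not contribute to anti-invariant relative cohomology.

Outside the sets $N_i\times N_i$, and their analogues in $W\times\R$, we use the pullback of $\eta_0$. For $\eta_\infty$, the obstruction at the $i$-th handle lies in $H^m(S^m\times S^m)^{\ot2}$. Evaluate it on the product of two $m$-cycles and the interval $|s|\le1$. By Stokes' theorem, the result is the integral of $\lambda+\tau^*\lambda$ minus the intersection number, which is zero. For $\eta$, the obstruction lies in $H^n\bigl((S^m\times D^{m+1},\partial)^{\times2}\bigr)=0$.

\emph{Families.} By (3), the standard forms make sense in a family wherever $\rho(p)$ or $\rho(q)$ is large, and we prescribe them there. For $\eta_\infty$, the relative cohomology of the fiber is a summand of $H^*_c(W\times W\times(-1,1);\Lambda)$. For $\eta$, it is a summand of $H^*_c((V,W)^{\times2};\Lambda)$. By Poincar\'e duality both vanish in degrees $\le2m$, so the forms extend.
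\end{proof}

\subsection{The graph model}\label{ss:model}

For a graph $\Gamma$ with $v$ vertices, define a local system on $B_0\times K^v$ by
\[
\cU_\Gamma=\bigotimes_{\text{edges}}\Lambda_\varepsilon\ot\bigotimes_{\text{hairs}}L .
\]
Let $\omega_\Gamma$ be the product of a propagator for each edge and a form $x$ for each hair. For a loop at $p$ we use $\sum_{\gamma\ne1}\eta(p,\gamma p)\gamma$. This gives a $\cU_\Gamma$-valued form on the fiberwise Fulton--MacPherson space $C_v(\widehat V)$, and likewise on $C_v(W\times\R)$. In the latter case we also allow \emph{$y$-hairs}, which carry the form $y$ and the coefficient $X$.

\begin{Lem}\label{lem:support}
Over each simplex, the function $\rho$ is bounded at all vertices on the support of $\omega_\Gamma$.
\end{Lem}

\begin{proof}
If $\rho$ is large enough at some vertex, the values of $\rho$ at the vertices have a gap of length greater than 1 above $a$. Let $S\ne\emptyset$ be the set of vertices beyond the gap. Suppose that $S$ has $e_1$ internal edges, $e_2$ edges to other vertices, and $h$ hairs. The corresponding factor of $\omega_\Gamma$ has degree $2m(e_1+e_2)+mh$. By Proposition~\ref{prop:prop}(3), it is pulled back from a manifold of dimension $n|S|+(c+1)e_2$. Since $c+1\le m$,
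\[
2m(e_1+e_2)+mh-(c+1)e_2\ \ge\ m(2e_1+e_2+h)\ \ge\ 3m|S|\ >\ n|S| .
\]
So this factor vanishes.
\end{proof}

For a set $S$ of vertices, cut all edges that leave $S$. Let $\Gamma_S$ be the resulting graph on $S$, with a $y$-hair for each cut edge. Let $\Gamma^S$ be the graph on the remaining vertices, with an ordinary hair for each cut edge.

Suppose that the $t$-coordinates of a configuration have a gap of length greater than 1, lying above $t=2$ in the case of $\widehat V$. Let $S$ be the set of vertices above it. Near this configuration,
\begin{equation}\label{eq:gap}
\omega_\Gamma=\pm\,\omega_{\Gamma_S}\wedge\omega_{\Gamma^S},
\end{equation}
where the coefficients of the new hairs are paired. In particular, contraction with the vector field that translates $S$ annihilates $\omega_\Gamma$.

\begin{Def}
For a local system $U$ on $B_0$, let
\[
\cM(U)=\Bigl(\bigoplus_\Gamma\Omega^{*-|\Gamma|}\bigl(B_0\times K^v;(\cU_\Gamma\ot U)^\vee\bigr)\Bigr)\Big/\text{isomorphisms}.
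\]
The sum runs over all graphs without $y$-hairs, including the disconnected ones and the empty one. We write its elements as $\phi\,\Gamma$.
\end{Def}

Let $\Phi$ be the product, over the vertices, of a function of $t$ that decreases from 1 to 0 near a large value. Define
\[
I(\phi\,\Gamma)=\int_{C_v(\widehat V)}\Phi\,\langle f^*\phi,\omega_\Gamma\rangle,\qquad
I_\infty(\phi\,\Gamma)=\int_{C_v(W\times\R)}d\Phi\wedge\langle f^*\phi,\omega_\Gamma\rangle .
\]
These are forms on $B_V$ and on $B_0$, respectively. In the first integral, a gap gives a vertical vector that annihilates the integrand. In the second, a gap gives two independent vectors that annihilate $\langle f^*\phi,\omega_\Gamma\rangle$, and a combination of them annihilates $d\Phi$ too. So configurations with a gap do not contribute. Together with Lemma~\ref{lem:support}, this shows that both integrals extend over compact sets and do not depend on $\Phi$. All signs are Koszul signs, with each vertex in degree $-n$.

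We define three operators on $\cM(U)$.
\begin{itemize}
\item $\delta_c$ is the sum of the contractions of edges other than loops. It is dual to the vertex splitting of Definition~\ref{def:GC}.
\item $\delta_b$ is the sum over all ways of replacing an edge by two hairs paired by $b$, according to $d\eta=\beta$.
\item $\delta_\infty\Gamma=\sum_{S\ne\emptyset}\pm I_\infty(\Gamma_S)\,\Gamma^S$. The coefficient $\phi$ stays under the integral sign, and the variables of $K^v$ outside $S$ are parameters.
\end{itemize}
Put $\delta=d+\delta_b+\delta_c$ and $D=\delta+\delta_\infty$.

\begin{Prop}\label{prop:chain}
We have $D^2=0$, and $I\colon\cM(U)\to\Omega^*(B_V;U^\vee)$ is a cochain map.
\end{Prop}

\begin{proof}
We apply Stokes' theorem. On a face where a set of points collides, each edge inside the set restricts to $\omega$, labeled by the constant path, plus the form of a loop. By the framing, the face is a product, and one factor is the compactified space of configurations in $\R^n$ modulo translation and scaling.

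For three or more points, any product of forms $\omega$ has integral zero over this factor. This is Kontsevich's vanishing lemma; see \cite[Chapter 9]{LV14}. For two points, only the terms with exactly one factor $\omega$ contribute, and they give $\delta_c$.

The derivative of $\langle f^*\phi,\omega_\Gamma\rangle$ gives $d+\delta_b$. On the support of $d\Phi$ there is a gap, and configurations with two gaps do not contribute. By \eqref{eq:gap}, the term with $d\Phi$ is therefore $I\delta_\infty$. Thus $dI=ID$.

Now allow $y$-hairs, and let $\delta$ act on them by $dy=-bx$. Then $\delta^2=0$. Since $d\lambda=\beta$, the operator $\delta$ is a coderivation of the coassociative operation $\Gamma\mapsto\sum_S\pm\Gamma_S\ot\Gamma^S$. Insert in $I_\infty$ a second cutoff $\Psi$, which increases from 0 to 1 at a very negative value of $t$. This does not change $I_\infty$. Integration against $d\Psi$ in place of $d\Phi$ gives $-I_\infty$. So Stokes' theorem, as above, gives
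\[
dI_\infty(\Gamma)=-I_\infty(\delta\Gamma)+\sum_S\pm(-1)^{|\Gamma_S|}I_\infty(\Gamma_S)\,I_\infty(\Gamma^S),
\]
with the signs $\pm$ of \eqref{eq:gap}. It follows that
\[
(\delta\delta_\infty+\delta_\infty\delta)\Gamma=\sum_S\pm(dI_\infty+I_\infty\delta)(\Gamma_S)\,\Gamma^S=-\delta_\infty^2\Gamma .\qedhere
\]
\end{proof}

The construction is local over $B_0$. Over a point, $\delta_b$ vanishes, and so does $\delta_\infty$ by \eqref{eq:degree}. There the cohomology of $\cM(\R)$ is dual to the homology of a complex $\cG$. This complex is defined as in Definition~\ref{def:GC}, but with all graphs and with the coefficients $\cU_\Gamma$. It is the symmetric coalgebra on the subcomplex $\cG^{\mathrm{conn}}$ of connected graphs.

Integrating $I$ over a cycle of $\cF$ gives compactly supported $\cU_\Gamma$-valued currents on the spaces $K^v$. So on the fiber, $I$ is dual to a $\pi_1B_V$-equivariant map
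\[
Z\colon H_*(\cF)\longrightarrow H_*(\cG).
\]
By Fubini's theorem, $Z$ is a map of coalgebras.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The twisted cohomology of the model}

Let $\cM_B(U)$ denote the model formed over $B$.

\begin{Prop}\label{prop:global}
For every finite set $Q$, the map
\[
I\colon\cM_B(X^{\ot Q})\to\Omega^*\bigl(B_V^a;(X^{\ot Q})^\vee\bigr)
\]
is a quasi-isomorphism.
\end{Prop}

\begin{proof}
Filter by the number of vertices. This filtration is finite in each degree by \eqref{eq:degree}, and the graded differential is $d+\delta_b$.

We introduce an auxiliary complex. Its graphs have no hairs, but have solid edges, dashed edges, and legs indexed by a subset $Q\setminus Q'$. All of these count towards the valence, and each carries a factor $\Lambda$. The coefficients are forms on $B\times K^v$ with values in the dual of the tensor product of these factors and $X^{\ot Q'}$. The differential is $d$ plus the sum of all ways of making a solid edge dashed.

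This complex maps to $(\cM_B(X^{\ot Q}),d+\delta_b)$. A dashed edge goes to two hairs paired by $b$, and a leg goes to a hair paired with the corresponding factor $X$. We claim that this map is a quasi-isomorphism. After filtering by the number of solid edges, only $d$ remains. For each point of $K^v$, the map on cohomology over $B$ is then dual to Proposition~\ref{prop:B}(1), with $S$ the set of hairs. The Serre spectral sequence over $K^v$, and averaging over isomorphisms of graphs, prove the claim.

Making a dashed edge solid is a homotopy from zero to multiplication by the total number of edges. So only graphs without edges contribute. Such a graph is a partition of $Q\setminus Q'$ into sets $A$ of size at least 3. Since $H_*(K;\Lambda^{\ot A})=\Lambda(A)$, we may also restrict to forms that are flat along $K^v$. These span a $D$-subcomplex
\[
\bigoplus_{Q'\subset Q}\ \bigoplus_{Q\setminus Q'=\bigsqcup A}\Omega^*\Bigl(B;\bigl(X^{\ot Q'}\ot{\textstyle\bigotimes_A}\Lambda(A)\bigr)^\vee\Bigr)
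\]
of $\cM_B(X^{\ot Q})$, and its inclusion is a quasi-isomorphism.

The integral $I_\infty$ vanishes on disconnected graphs, since their components can be translated independently. On the one-vertex graph with legs $A$ it equals $\pm\kappa_A$. Thus, on this subcomplex, $D-d$ removes one vertex $A$ and multiplies by $\pm\kappa_A$.

By Proposition~\ref{prop:B}(2), the $d$-cohomology is a sum over the partitions of $Q$ with three kinds of blocks: vertices, plain blocks and $e$-blocks. The first two kinds have size at least 3, and the next differential changes a vertex into a plain block. So only the partitions into $e$-blocks survive. They are represented by products of the classes $\kappa^e_A$ on the empty graph. By Proposition~\ref{prop:stable}(2), $I$ maps them isomorphically onto the cohomology of the target.
\end{proof}

\subsection{The homology of the fiber}

\begin{Thm}\label{thm:fiber}
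The map $Z\colon H_*(\cF^a)\to H_*(\cG)$ is an isomorphism.
\end{Thm}

\begin{proof}
The source is $L$-tame in each degree by Proposition~\ref{prop:tame}. So is the target. Indeed, after filtering by the number of vertices plus edges, the monodromy is the action on the factors $L$ of $\cU_\Gamma$. Hence the kernel and cokernel of each $Z_k$ are tame.

The map $Z_0$ is an isomorphism. If the theorem fails, let $k$ be minimal such that $\ker Z_k$ or $\operatorname{coker}Z_{k+1}$ is nonzero. Let $Y$ be the first of these two modules that is nonzero. By Lemma~\ref{lem:devissage}(3), there is a $Q$ such that $(Y\ot X^{\ot Q})^\vee$ has a nonzero invariant.

Consider the cone of $I$, with coefficients $X^{\ot Q}$, over the simplices of $B$. Its cohomology groups form local systems $\mathcal H^q$ on $B$. They vanish for $q<k$, and $\mathcal H^k$ contains $(Y\ot X^{\ot Q})^\vee$. The skeletal spectral sequence shows that the $k$-th cohomology of the global cone is $H^0(B;\mathcal H^k)\ne0$. This contradicts Proposition~\ref{prop:global}.
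\end{proof}

\subsection{The homotopy groups}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:fiber} and \eqref{eq:degree}, $H_1(\cF^a)=0$. By Lemma~\ref{lem:H1}, the universal cover of $\cF^a$ has homology $H_*(\cG)$. This coalgebra is cofree, so the real homotopy groups are its primitives. Hence $Z$ gives an isomorphism
\[
\pi_k\cF^a\ot\R\cong H_k(\cG^{\mathrm{conn}}).
\]
Since $Z$ is defined on $\cF$, the long exact sequence of \eqref{eq:fib} splits. For $k\ge2$ we obtain a $\pi_1B_V^a$-equivariant isomorphism
\[
\pi_k\cF\ot\R\cong H_k(\cG^{\mathrm{conn}})\oplus(\pi_k\cF'\ot\R).
\]

We take invariants. On the left we get $\pi_k\cF_0\ot\R$, by Proposition~\ref{prop:tame} and Lemma~\ref{lem:devissage}(3). The action on $\pi_k\cF'$ is trivial.

The action on $H_k(\cG^{\mathrm{conn}})$ is determined by $D$ over 1-simplices, where $\delta_\infty$ vanishes by \eqref{eq:degree}. The dual of $\delta_b$ lowers the number of hairs. So $H_k(GC_n(K))$ is a submodule with trivial action, and the quotient is tame and positive. Therefore
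\[
\pi_k\cF_0\ot\R\cong H_k(GC_n(K))\oplus(\pi_k\cF'\ot\R).
\]

It remains to compute $\cF'$. By Theorem~\ref{thm:GRW} with $Y=K$, the map $B_V^+\to B_W^+$ is an isomorphism on rational homotopy groups, which are $H_j(K;\Q)$ for $j>0$. By the proof of Proposition~\ref{prop:stable}(4), $BGL^+\to BP^+$ is a rational equivalence. So $\pi_k\cF'\ot\Q$ is the rational $\pi_{k+1}$ of the fiber of the hyperbolic map $BGL^+\to BG^+$.

For $j\ge1$, the rational homotopy of $BG^+$ is
\[
\pi_jBG^+\ot\Q\cong K_j(R)^+_\Q\oplus L_{2m+j}(R)_\Q,
\]
and the hyperbolic map is the projection of $K_j(R)_\Q$ onto the first summand \cite{Cal,HS}. Hence $\pi_k\cF'\ot\Q\cong K_{k+1}(R)^-_\Q\oplus L_{2m+k+2}(R)_\Q$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unframed}]
By Borel's theorem, $K_*(\Z)_\Q$ is $\Q$ in degrees $0,5,9,\dots$ and zero otherwise. Duality acts by $+1$ in degree 0 and by $-1$ in the other degrees \cite{FH78}. So the last two summands in Theorem~\ref{thm:main} are
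\[
\bigoplus_{i\ge1}H_{k-4i}(\pi;\Q)\quad\text{and}\quad\bigoplus_{i\ge1}H_{n+k+1-4i}(\pi;\Q).
\]
The fiber of $\cF_0\to B\Diff_\partial(M)$ is $\Map_\partial(M,SO(n))$. Its $k$-th rational homotopy group is $\bigoplus_{i=1}^mH_{n+k+1-4i}(\pi;\Q)$. It suffices to show that the connecting maps vanish rationally.

These maps record the relative vertical Pontryagin classes of a bundle over a sphere. Since $M$ is aspherical and $\pi_1\partial M\cong\pi$, the total space is homotopy equivalent to the product, relative to the boundary. The assumption on $L$-theory implies the Novikov conjecture for $\pi$, so the relative higher signatures vanish. By Poincar\'e duality, the relative $L$-classes vanish, and so do the Pontryagin classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
The manifold $M=K_r\times D^{n-2}$ is the exterior of the trivial link. Isotopy extension and the Smale--Hirsch theorem give, up to components, a fiber sequence
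\[
\bEmb_c\bigl(\textstyle\bigsqcup_r\R^{n-2},\R^n\bigr)\to B\Diff^{\fr}_\partial(M)\to B\Diff^{\fr}_\partial(D^n).
\]
A disk in $M$ gives a section. The assembly maps of a free group are rational isomorphisms \cite{Wal78,Cap73}. Apply Theorem~\ref{thm:main} to $K_r$ and to a point; in the second case the groups are finite-dimensional. The difference consists of the reduced graph homology, a copy of $H_1(K_r;\Q)=\Q^r$ when $k-4i=1$ for some $i\ge1$, and another copy when $n+k+1-4i=1$ for some $i$.
\end{proof}

\small
\begin{thebibliography}{KuRW20}
\bibitem[Bak81]{Bak81} A. Bak, \emph{$K$-theory of forms}, Ann. of Math. Studies 98, 1981.
\bibitem[BP17]{BP17} B. Botvinnik and N. Perlmutter, \emph{Stable moduli spaces of high-dimensional handlebodies}, J. Topol. 10 (2017).
\bibitem[BG]{BG} R. Budney and D. Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.
\bibitem[BLR75]{BLR75} D. Burghelea, R. Lashof and M. Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math. 473, 1975.
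\bibitem[Cal+]{Cal} B. Calm\`es et al., \emph{Hermitian K-theory for stable $\infty$-categories II}, arXiv:2009.07224.
\bibitem[CILW]{CILW} R. Campos, N. Idrissi, P. Lambrechts and T. Willwacher, \emph{Configuration spaces of manifolds with boundary}, arXiv:1802.00716.
\bibitem[Cap73]{Cap73} S. Cappell, \emph{Mayer--Vietoris sequences in hermitian $K$-theory}, in Lecture Notes in Math. 343, 1973.
\bibitem[Dja12]{Dja12} A. Djament, \emph{Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, J. K-Theory 10 (2012).
\bibitem[DV19]{DV19} A. Djament and C. Vespa, \emph{Foncteurs faiblement polynomiaux}, Int. Math. Res. Not. (2019).
\bibitem[FH78]{FH78} F. T. Farrell and W. C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. 32, 1978.
\bibitem[FNW]{FNW} M. Felder, F. Naef and T. Willwacher, \emph{Stable cohomology of graph complexes}, arXiv:2106.12826.
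\bibitem[Fer25]{Fer25} J. L. Fernandes, \emph{Stable moduli spaces of odd-dimensional manifold triads}, arXiv:2510.17986.
\bibitem[FM26]{FM26} J. L. Fernandes and S. Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.
\bibitem[FTW17]{FTW17} B. Fresse, V. Turchin and T. Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.
\bibitem[FTW20]{FTW20} B. Fresse, V. Turchin and T. Willwacher, \emph{On the rational homotopy type of embedding spaces of manifolds in $\R^n$}, arXiv:2008.08146.
\bibitem[GRW17]{GRW17} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).
\bibitem[GK15]{GK15} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem[GW99]{GW99} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory. II}, Geom. Topol. 3 (1999).
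\bibitem[HS]{HS} F. Hebestreit and W. Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.
\bibitem[Iri26]{Iri26} D. Irikura, \emph{Infinite-dimensionality of the rational homotopy groups of the space of long embeddings of codimension 2}, arXiv:2606.01903.
\bibitem[Kon94]{Kon94} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics II, 1994.
\bibitem[Kra22]{Kra22} M. Krannich, \emph{A homological approach to pseudoisotopy theory. I}, Invent. Math. 227 (2022).
\bibitem[KrRW]{KrRW} M. Krannich and O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, arXiv:2109.03500.
\bibitem[KT99]{KT99} G. Kuperberg and D. Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.
\bibitem[KuRW20]{KuRW20} A. Kupers and O. Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma 8 (2020).
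\bibitem[LV14]{LV14} P. Lambrechts and I. Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).
\bibitem[Les11]{Les11} C. Lescop, \emph{Invariants of knots and 3-manifolds derived from the equivariant linking pairing}, in Chern--Simons gauge theory: 20 years after, 2011.
\bibitem[RW13]{RW13} O. Randal-Williams, \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. 64 (2013).
\bibitem[RW18]{RW18} O. Randal-Williams, \emph{Cohomology of automorphism groups of free groups with twisted coefficients}, Selecta Math. 24 (2018).
\bibitem[RW22]{RW22} O. Randal-Williams, \emph{Diffeomorphisms of discs}, Proc. ICM 2022, Vol. 4, 2856--2878.
\bibitem[SW12]{SW12} K. Sakai and T. Watanabe, \emph{1-loop graphs and configuration space integral for embedding spaces}, Math. Proc. Cambridge Philos. Soc. 152 (2012).
\bibitem[Wal78]{Wal78} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978).
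\bibitem[Wat]{Wat} T. Watanabe, \emph{Theta-graph and diffeomorphisms of some 4-manifolds}, arXiv:2005.09545.
\end{thebibliography}

\end{document}
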